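\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{situ}[thm]{Situation}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cl}[1]{\langle #1 \rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
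\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Nm}{Nm}

\title{Seshadri Constants of Congruence Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the order of growth of the Seshadri constant at a very general point in the principal congruence covers of an irreducible Shimura variety of dimension $n$: it is the $n$-th root of the volume, the largest order possible. We also obtain the matching multiplicity estimate for automorphic forms. The argument applies to any polarized variety with a suitable self-correspondence, and a variant applies to Galois covers whose subcovers have maximal essential dimension. As applications we find the exact growth exponents for the moduli spaces of polarized K3 surfaces, and for the moduli spaces of curves with odd level structure.
\end{abstract}

\tableofcontents

\subsection*{Preamble}

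Varieties are complex and irreducible. A \emph{polarized variety} $(X,L)$ is a normal projective variety $X$, of dimension $n \geq 1$, with an ample $\Q$-line bundle $L$. We put $\vol(L) = L^n$. Two $\Q$-line bundles are called equal if they have isomorphic positive multiples of the same order, and in the expression $H^0(X,mL)$ the integer $m$ is positive and sufficiently divisible. A property holds at a \emph{very general} point if it holds outside countably many proper closed subvarieties. For positive quantities, $a \asymp b$ means that $a/b$ and $b/a$ are both bounded.

\section{Introduction}

Let $(X,L)$ be a polarized variety and $x \in X$ a smooth point. Two numbers describe how the sections of the multiples of $L$ behave at $x$:
\[ \ep(L,x) = \inf_{C \ni x} \frac{L \cdot C}{\mult_x C}, \qquad \tau(L,x) = \sup_{m} \sup_{0 \neq s \in H^0(X,mL)} \frac{\ord_x s}{m} . \]
The first, in which $C$ runs over irreducible curves, is Demailly's \emph{Seshadri constant}. For large $m$ the sections of $mL$ realize all jets at $x$ up to order about $m\,\ep(L,x)$ \cite[Thm.~5.1.17]{Laz}. The second is the best constant in a multiplicity estimate at $x$. Both are constant on very general points, and we write $\ep(L)$ and $\tau(L)$ for these values. One always has
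\begin{equation}
\label{trivial}
\ep(L) \leq \vol(L)^{1/n} \leq \tau(L) .
\end{equation}
There is no general inequality in the other direction: on a product of two curves, $\ep(L)$ sees only the smaller of the two degrees of $L$.

Varieties with many coverings are a natural source of large Seshadri constants. Hwang and To \cite{HT99} \cite{HT00} bounded the Seshadri constants of a compact locally symmetric variety from below in terms of its injectivity radius. In particular these tend to infinity along a tower of principal congruence covers. Results of this type have since been proved in much greater generality \cite{Yeung} \cite{DD} \cite{Mem23}. They leave open the true size of the constants.
\begin{quote}
\textbf{Question:} At what rate do $\ep(L)$ and $\tau(L)$ grow with the level?
\end{quote}
We show that both grow at the rate of the middle term of (\ref{trivial}).

\subsection{Applications}

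We begin with three families of examples, and state the general theorems behind them in \S\ref{generalsec}.

\subsubsection{Locally Symmetric Varieties}

Let $\G \subset \GL_w$ be a simply connected, almost $\Q$-simple algebraic group over $\Q$ whose symmetric space $D$ is Hermitian of dimension $n \geq 1$. Put $\Gamma(1) = \G(\Q) \cap \GL_w(\Z)$, and let $\Gamma(N) \subset \Gamma(1)$ be the kernel of reduction modulo $N$. For $\Gamma \subset \Gamma(1)$ of finite index, let $X_\Gamma$ be the Baily--Borel compactification of $\Gamma \backslash D$. It carries an ample $\Q$-line bundle $L_\Gamma$ coming from the canonical bundle of $D$, and $\vol(L_\Gamma) \asymp [\Gamma(1) : \Gamma]$. If $\Gamma$ is cocompact and torsion-free, then $L_\Gamma$ is the canonical bundle of $X_\Gamma$.

\begin{thm}[\textbf{Congruence Covers}]
\label{congthm}
There are constants $C, a > 0$, depending only on $\G \subset \GL_w$, with the following properties.
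\begin{itemize}
\item[(i)] If $\Gamma = \Gamma(N)$ for some $N \geq 1$, then
\[ C^{-1} \vol(L_\Gamma)^{1/n} \leq \ep(L_\Gamma) \leq \tau(L_\Gamma) \leq C \vol(L_\Gamma)^{1/n} . \]
\item[(ii)] For any group $\Gamma$ with $\Gamma(N) \subset \Gamma \subset \Gamma(1)$, the same inequalities hold with $C (\log 2N)^a$ in place of $C$.
\end{itemize}
\end{thm}

For $\G = \Sp_{2g}$ the volume has order $N^{g(2g+1)}$ and $n = g(g+1)/2$. The theorem then reads as follows.

\begin{cor}[\textbf{Multiplicity Estimate}]
\label{siegelcor}
Let $z$ be a very general point of the Siegel upper half space of genus $g$, and put $\theta = (4g+2)/(g+1)$. There is a constant $C_g$ such that, for all $N$:
\begin{itemize}
\item[-] a non-zero modular form of weight $m$ for $\Gamma(N)$ vanishes at $z$ to order at most $C_g \, m N^{\theta}$;
\item[-] for all sufficiently large and divisible $m$, every jet at $z$ of order at most $C_g^{-1} m N^{\theta}$ is the jet of such a form.
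\end{itemize}
\end{cor}

\noindent For $g = 1$ this is the familiar $mN^3$ of the valence formula. For $g \geq 2$, taking norms down to level one gives the first statement only with the exponent $g(2g+1)$, whereas $\theta < 4$.

Two standard properties of Seshadri constants \cite[Prop.~5.1.9, Thm.~5.1.22]{Laz}, the second due to McDuff and Polterovich, turn Theorem~\ref{congthm} into geometric statements.

\begin{cor}
Let $\Gamma = \Gamma(N)$, and let $C$ be as in Theorem~\ref{congthm}.
\begin{itemize}
\item[(i)] A $j$-dimensional subvariety $W \subset X_\Gamma$ through a very general point $x$ satisfies
\[ L_\Gamma^j \cdot W \geq C^{-j} \vol(L_\Gamma)^{j/n} \mult_x W . \]
\item[(ii)] If $\Gamma$ is cocompact and torsion-free, then any fraction less than $C^{-n}$ of the volume of $X_\Gamma$ can be filled by a single symplectically embedded ball, for the Bergman form.
\end{itemize}
\end{cor}

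\subsubsection{Moduli of K3 Surfaces}

The varieties in question need not cover a common base. Let $\Lambda$ be an even lattice of signature $(2,n)$ with $n \geq 3$. Let $\widetilde{O}^{+}(\Lambda)$ be the group of isometries which act trivially on $\Lambda^{\vee}/\Lambda$ and preserve a component $D$ of the period domain. We write $\lambda$ for the Hodge bundle on the Baily--Borel compactification of $\widetilde{O}^{+}(\Lambda) \backslash D$.

\begin{thm}[\textbf{Orthogonal Modular Varieties}]
\label{k3thm}
If $\Lambda$ has a hyperbolic plane $U$ as an orthogonal summand, then
\[ \ep(\lambda) \asymp \tau(\lambda) \asymp \vol(\lambda)^{1/n} \]
with constants depending only on $n$. In particular, on the moduli space $\mathcal{F}_g$ of quasi-polarized K3 surfaces of genus $g$,
\[ \ep(\lambda) \asymp \tau(\lambda) \asymp g^{10/19} . \]
\end{thm}

\subsubsection{Curves with Level Structure}

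Nor do the varieties need to be locally symmetric. Fix $g \geq 3$ and an ample line bundle $L$ on the coarse space $\overline{M}_g$. Let $\overline{M}_g[N]$ be the normalization of $\overline{M}_g$ in the moduli space of curves with symplectic level $N$ structure, and let $L_N$ be the pullback of $L$.

\begin{thm}[\textbf{Moduli of Curves}]
\label{mgthm}
As $N$ ranges over the odd positive integers,
\[ \ep(L_N) \asymp \tau(L_N) \asymp N^{g(2g+1)/(3g-3)} . \]
\end{thm}

\subsubsection{The Role of the Hypotheses}

Theorem~\ref{congthm} does not hold at every point. In the situation of Corollary~\ref{siegelcor}, the diagonally embedded modular curve has degree $O(N^3)$. The Seshadri constant at its points is therefore $O(N^3)$, and $3 < \theta$ once $g \geq 2$.

Nor does the conclusion hold for arbitrary covers of a locally symmetric variety. There are compact ball quotient surfaces which map onto a curve of genus at least two (see \cite{Deraux}). Any finite \'etale cover $X'$ of such a surface fibres over a curve $B$ of genus at least two. Pulling $X'$ back along \'etale covers of $B$ makes the volume as large as we like and does not change the fibres, so the Seshadri constants stay bounded. These covers have injectivity radius at least that of $X'$, which can be chosen arbitrarily large in advance.

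\subsection{The General Case}
\label{generalsec}

\subsubsection{Correspondences}

\begin{situ}
\label{corrsit}
Let $(X,L)$ be a polarized variety of dimension $n$. Let $\pi_1, \pi_2 : X' \to X$ be finite surjective morphisms from a normal variety such that $\pi_1^* L = \pi_2^* L$. Put $\delta = \deg \pi_1$.
\end{situ}

\begin{defn}
The correspondence $(\pi_1,\pi_2)$ \emph{preserves a fibration} if there is a field $\C \subset F \subset \C(X)$ with $0 < \trdeg_{\C} F < n$ such that $\pi_1^* F$ and $\pi_2^* F$ have the same algebraic closure in $\C(X')$.
\end{defn}

\begin{thm}[\textbf{Correspondences}]
\label{corrthm}
In Situation~\ref{corrsit}, suppose that $(\pi_1,\pi_2)$ preserves no fibration. Then
\[ \tau(L) \leq (2\delta)^{n-1} \ep(L) . \]
Consequently $\ep(L)$ and $\tau(L)$ both lie within a factor $(2\delta)^{n-1}$ of $\vol(L)^{1/n}$.
\end{thm}

\noindent The constant involves only $n$ and $\delta$. Theorems~\ref{congthm} and \ref{k3thm} follow by finding Hecke correspondences whose degrees stay small as the volume grows.

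\subsubsection{Galois Covers}

\begin{defn}
Let $\pi : X' \to X$ be a finite, possibly ramified, Galois cover of normal projective varieties of dimension $n$, with group $G$. We call $\pi$ \emph{totally incompressible} if $G$ acts trivially on every $G$-stable field $\C \subset F \subset \C(X')$ with $\trdeg_{\C} F < n$.
\end{defn}

\noindent In other words, every non-trivial Galois subcover of $\pi$ has essential dimension $n$.

\begin{thm}[\textbf{Galois Covers}]
\label{galthm}
Let $(X,L)$ be a polarized variety of dimension $n$, let $\pi : X' \to X$ be totally incompressible with group $G$, and put $L' = \pi^* L$. Then
\[ \tau(L') \leq 2^{n-1} \ep(L') + \tau(L) . \]
Consequently $\ep(L') \geq 2^{1-n} \big( |G|^{1/n} \vol(L)^{1/n} - \tau(L) \big)$.
\end{thm}

\subsection{An Outline of the Arguments}

For two points $x$ and $y$ of $X$, let $\rho(x,y)$ measure how deeply a section can vanish at $x$ without vanishing at $y$. On very general points $\rho$ satisfies the triangle inequality. Its balls are Zariski closed sets. As the radius goes from $\ep(L)$ to $\tau(L)$ they grow from curves to the whole of $X$.

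If $\tau(L)/\ep(L)$ is large, the dimension of the balls must be constant over a long range of radii. The triangle inequality then forces their components to be the fibres of a rational map. A correspondence of degree $\delta$ distorts $\rho$ by at most a factor $\delta$. So if the range of radii is long compared with $\delta$, the correspondence must carry this fibration to itself. On a locally symmetric variety that is impossible, because the lattice and one well-chosen Hecke element generate a dense group of automorphisms of $D$.

For a Galois cover the fibration is equivariant, and incompressibility makes its fibres $G$-invariant. A section which vanishes deeply at one point then vanishes deeply along a whole $G$-orbit, and its norm is subject to the multiplicity estimate on the base.

\subsection{Comparison with Other Work}

For compact ball quotients, Hwang and To \cite{HT99} prove $\ep(K_X,x) \geq (n+1) \sinh^2(i_x/2)$, where $i_x$ is the injectivity radius and the holomorphic sectional curvature is $-1$. Up to a constant, this is the $n$-th root of the volume of the largest embedded geodesic ball about $x$. Theorem~\ref{congthm} replaces that volume by the volume of $X$. Other domains are treated in \cite{HT00}, non-positively curved manifolds in \cite{Yeung}, and varieties with large fundamental group in \cite{DD}. Memariansorkhabi \cite{Mem23} \cite{Mem26} gives bounds on Seshadri constants or degrees of subvarieties for non-compact ball quotients and Hilbert modular varieties. The injectivity radius method has the advantage of applying at a prescribed point, while ours needs the point to be very general.

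The principle that a small Seshadri constant at a very general point comes from a fibration is due to Hwang and Keum \cite{HK} and, for surfaces, Nakamaye \cite{Nak03}. It rests on the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}. The radii at which base loci jump in dimension are studied by Ambro and Ito \cite{AI} under the name of successive minima; see also \cite{Bal}. Our Lemma~\ref{difflem} and Proposition~\ref{plateau} are versions of these ideas, and we prove them in the form we need. On a surface one can sometimes exclude fibrations outright, for instance when the Picard number is one (cf.\ \cite{Ste}). In general the fibration is only a rational map, and rational fibrations always exist. What we add is a description of the fibration that survives finite correspondences with a controlled loss, so that arithmetic can be used to exclude it. Hecke correspondences here play the part that translations play for abelian varieties \cite{Nak96}.

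Finally, the recent preprints \cite{OAIa} \cite{OAIb} show that the Seshadri constant at $r$ very general points equals $(L^n/r)^{1/n}$ once $r$ exceeds a threshold depending on $(X,L)$. We work with one point and let $X$ vary. We obtain the exact exponent, but we do not determine whether $\ep(L)/\vol(L)^{1/n}$ tends to $1$ in our examples.

\section{Recollections on Generic Points}
\label{recsec}

Each argument in \S\S\ref{recsec}--\ref{proofsec} involves finitely many varieties, line bundles and morphisms. We fix a countable algebraically closed field $k \subset \C$ over which they are all defined.

A point $x \in X(\C)$ is \emph{generic} if it lies on no proper closed subvariety defined over $k$. Evaluation at $x$ then identifies the function field $k(X)$ with a subfield $k(x)$ of $\C$. Very general points are generic. Generic points are smooth, their images and preimages under finite surjective morphisms are generic, and such morphisms are \'etale above them. The group $\Aut(\C/k)$ acts transitively on the generic points of $X$. It preserves intersection numbers, multiplicities and orders of vanishing. Hence $\ep(L,x) = \ep(L)$ and $\tau(L,x) = \tau(L)$ for every generic $x$.

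\begin{notn}
We write $\cl{x}$ for the algebraic closure of $k(x)$ in $\C$. For a field $k \subset E \subset \C$ we write $\td(y/E)$ for the transcendence degree of $E(y)$ over $E$, and we put $\td(y/x) = \td(y/k(x))$.
\end{notn}

If $E$ is algebraically closed, the \emph{locus} of $y$ over $E$ is the smallest closed subset of $X$ defined over $E$ which contains $y$. It is an irreducible variety of dimension $\td(y/E)$. Conversely, if $E$ is also countable, every closed subvariety defined over $E$ is the locus of one of its complex points. We also use that a closed subvariety of $X$ has a smallest field of definition containing $k$.

The first inequality of (\ref{trivial}) is \cite[Prop.~5.1.9]{Laz}. The second follows by comparing $h^0(X,mL) \sim \vol(L) m^n/n!$ with the number $\binom{q+n-1}{n}$ of conditions for vanishing to order $q$ at a smooth point.

\section{The Vanishing Distance and its Balls}

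Throughout this section $(X,L)$ is a polarized variety of dimension $n$.

\subsection{The Triangle Inequality}

\begin{defn}
For $x \in X$ generic, $z \in X$ arbitrary and $t \geq 0$, set
\begin{align*}
\rho(x,z) &= \sup \left\{ \frac{\ord_x s}{m} : s \in H^0(X,mL),\ s(z) \neq 0 \right\}, \\
B(x,t) &= \{ z \in X : \rho(x,z) \leq t \} .
\end{align*}
\end{defn}

Replacing a section by a power shows that $\rho$ does not depend on how divisible we require $m$ to be. The function $\rho$ is invariant under $\Aut(\C/k)$. The set $B(x,t)$ is the common zero locus of the sections $s \in H^0(X,mL)$ with $\ord_x s > mt$. For each $m$ these sections form a linear subspace defined over $k(x)$. So $B(x,t)$ is Zariski closed and defined over $k(x)$.

\begin{lem}
\label{difflem}
Let $x$ and $y$ be generic points, not necessarily algebraically independent of each other. Then every non-zero $s \in H^0(X,mL)$ satisfies
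\[ \ord_y s \geq \ord_x s - m \rho(x,y) . \]
\end{lem}

\begin{proof}
Put $q = \ord_x s$ and $r = \lceil q - m\rho(x,y) \rceil$, and assume $r \geq 1$. We show that every section of $mL$ of order at least $q$ at $x$ has order at least $r$ at $y$. Such sections are spanned by those defined over $k(x)$. So it is enough to treat a section $\sum_i f_i(x) s_i$, where the $s_i$ form a basis of $H^0(X,mL)$ defined over $k$, and $f_i \in k(X)$.

Choose a smooth affine open set $V \subset X$, defined over $k$, on which the $f_i$ are regular, $mL$ is trivial, and there are \'etale coordinates. We take the trivialization and the coordinates over $k$. Both $x$ and $y$ lie in $V$. Consider the regular function
\[ S(u,v) = \sum_i f_i(u) s_i(v) \]
on $V \times V$. Its derivatives in $v$ of order less than $q$ are defined over $k$ and vanish at $(x,x)$, so they vanish on the diagonal. Thus $S$ vanishes to order at least $q$ along the diagonal.

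Let $\alpha$ be a multi-index with $|\alpha| < r$. The function $\partial_u^{\alpha} S$ vanishes to order at least $q - |\alpha|$ along the diagonal. Therefore
\[ (\partial_u^{\alpha} S)(x, \cdot) = \sum_i (\partial^{\alpha} f_i)(x) \, s_i \]
is a global section of $mL$ whose order at $x$ is at least $q - |\alpha| > m\rho(x,y)$. By the definition of $\rho$ it vanishes at $y$. Hence $\partial_u^{\alpha} S$ vanishes on the locus $\Sigma \subset V \times V$ of $(x,y)$ over $k$.

Since $y$ is generic, the second projection $\Sigma \to V$ is dominant. It is smooth on a dense open subset of $\Sigma$ defined over $k$, and this subset contains $(x,y)$. So there is a holomorphic map $\phi$, defined near $y$, with $\phi(y) = x$ and $(\phi(v),v) \in \Sigma$. Taylor expansion in $u$ about $\phi(v)$ gives $S(u,v) = O(|u - \phi(v)|^r)$ near $(x,y)$, in local coordinates. Setting $u = x$ we obtain
\[ S(x,v) = O(|\phi(y) - \phi(v)|^r) = O(|v-y|^r) . \qedhere \]
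\end{proof}

\begin{cor}
\label{triangle}
If $x$ and $y$ are generic and $z$ is arbitrary, then $\rho(x,z) \leq \rho(x,y) + \rho(y,z)$.
\end{cor}

\begin{proof}
If $s \in H^0(X,mL)$ does not vanish at $z$, then $\ord_x s \leq m\rho(x,y) + \ord_y s$ and $\ord_y s \leq m\rho(y,z)$.
\end{proof}

\subsection{Finite Morphisms}

Let $\pi : X' \to X$ be a finite surjective morphism of degree $\delta$ from a normal variety, and write $\rho'$ for the function attached to $(X', \pi^* L)$. Since $X$ is normal, a section $s \in H^0(X', m\pi^*L)$ has a norm $\Nm(s) \in H^0(X, m\delta L)$. Near a generic point $y \in X$ the norm is the product of the $\delta$ branches of $s$, so
\begin{equation}
\label{normeq}
\ord_y \Nm(s) = \sum_{\pi(y') = y} \ord_{y'} s .
\end{equation}

\begin{lem}
\label{finitelem}
Let $x' \in X'$ be generic and $x = \pi(x')$.
\begin{itemize}
\item[(i)] For every $y' \in X'$ we have $\rho(x, \pi(y')) \leq \rho'(x',y')$.
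\item[(ii)] Every generic $y \in X$ has a preimage $y'$ with $\rho'(x',y') \leq \delta \rho(x,y)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), pull back sections. Suppose that (ii) fails. Then for each preimage $y'$ of $y$ there is a section of some $m\pi^*L$ which does not vanish at $y'$ and has order greater than $m\delta\rho(x,y)$ at $x'$. After taking powers we may assume that $m$ is the same for all $y'$. A general linear combination $s$ of these sections vanishes at no preimage of $y$, and $\ord_{x'} s > m\delta\rho(x,y)$. By (\ref{normeq}), the section $\Nm(s)$ of $m\delta L$ does not vanish at $y$ and has order greater than $m\delta\rho(x,y)$ at $x$. This contradicts the definition of $\rho(x,y)$.
\end{proof}

\subsection{Dimensions of Balls}

\begin{defn}
For $t \geq 0$, let $d(t)$ be the maximum of $\td(y/x)$ over all pairs of generic points with $\rho(x,y) \leq t$. A pair which attains this maximum is called \emph{$t$-extremal}.
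\end{defn}

The pair $(x,x)$ always qualifies, so $d$ is a non-decreasing function with values in $\{0, \hdots, n\}$. By transitivity of $\Aut(\C/k)$, each generic point is the first member of some $t$-extremal pair, and the second member of another.

\begin{rem}
Geometrically, $d(t)$ is the largest dimension of a component of $B(x,t)$ which sweeps out $X$ as $x$ moves. The component is not required to contain $x$. This freedom is what allows us to use Lemma~\ref{finitelem}(ii), where we cannot choose the preimage.
\end{rem}

\begin{lem}
\label{endlem}
If $t > \ep(L)$, then $d(t) \geq 1$. If $d(t) = n$, then $\tau(L) \leq t$.
\end{lem}

\begin{proof}
Let $x$ be generic and $t > \ep(L)$. There is a curve $C \ni x$ with $L \cdot C < t \mult_x C$. A section $s$ of $mL$ which does not vanish on $C$ satisfies $\ord_x s \cdot \mult_x C \leq m L \cdot C$, and so $\ord_x s < mt$. Thus $C \subset B(x,t)$. As $C$ contains $x$, it lies in no proper closed subvariety defined over $k$. Hence all but countably many $y \in C$ are generic. Only countably many are algebraic over $k(x)$, so $d(t) \geq 1$.

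If $d(t) = n$, then for some generic $x$ the set $B(x,t)$ contains a point $y$ with $\td(y/x) = n$. Since $B(x,t)$ is closed and defined over $k(x)$, it is all of $X$. So no non-zero section of $mL$ has order greater than $mt$ at $x$.
\end{proof}

\begin{prop}
\label{plateau}
Suppose that $d(t) = d(2t) = e$, with $0 < e < n$.
\begin{itemize}
\item[(i)] For $y$ generic, the field $E_y = \cl{x} \cap \cl{y}$ is the same for all $x$ such that $(x,y)$ is $t$-extremal. It has transcendence degree $n-e$ over $k$.
\item[(ii)] There is a field $k \subset F \subset k(X)$ such that, for every generic $y$, its image $F_y$ under evaluation at $y$ is $E_y \cap k(y)$. The field $E_y$ is the algebraic closure of $F_y$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $y$, and choose $z$ such that $(y,z)$ is $t$-extremal. Let $W$ be the locus of $z$ over $\cl{y}$. It has dimension $e$ and lies in $B(y,t)$. Let $E \subset \cl{y}$ be the algebraic closure of the smallest field of definition of $W$ containing $k$. Since $z \in W$ is a generic point of $X$,
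\begin{equation}
\label{lowertd}
n = \td(z/k) \leq \trdeg_k E + e .
\end{equation}

Now let $x$ be any point such that $(x,y)$ is $t$-extremal. By Corollary~\ref{triangle} we have $W \subset B(x,2t)$. Let $W'$ be an irreducible component of $B(x,2t)$ containing $W$. It is defined over $\cl{x}$, so it is the locus over $\cl{x}$ of some point $z'$. A closed set defined over $k$ which contains $z'$ contains $W'$, and hence $z$. So $z'$ is generic, and
\[ \dim W' = \td(z'/x) \leq d(2t) = e . \]
Thus $W = W'$. In particular $W$ is defined over $\cl{x}$, and $E$ is contained in $E' = \cl{x} \cap \cl{y}$.

On the other hand $\td(y/E') \geq \td(y/x) = e$. As $E' \subset \cl{y}$, this gives $\trdeg_k E' \leq n-e$. Comparing with (\ref{lowertd}), the algebraically closed fields $E \subset E'$ both have transcendence degree $n-e$, so they are equal. The field $E$ was chosen before $x$, which proves (i).

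By (i) we have $E_{\sigma y} = \sigma(E_y)$ for $\sigma \in \Aut(\C/k)$. So the field
\[ F = \{ f \in k(X) : f(y) \in E_y \} \]
does not depend on the generic point $y$, and $F_y = E_y \cap k(y)$. Moreover $E_y$ is stable under $\Aut(\C/k(y))$. It therefore contains all conjugates over $k(y)$ of each of its elements, and the minimal polynomials of these elements have coefficients in $F_y$. Hence $E_y$ is algebraic over $F_y$.
\end{proof}

\section{Proofs of the General Theorems}
\label{proofsec}

\subsection{Proof of Theorem~\ref{corrthm}}

We claim that
\begin{equation}
\label{jump}
0 < d(t) < n \quad \Longrightarrow \quad d(2\delta t) > d(t) .
\end{equation}
Suppose instead that $d(t) = d(2\delta t) = e$ with $0 < e < n$. Then Proposition~\ref{plateau} applies at the radius $\delta t$. Let $E_y$ and $F$ be the fields it provides.

Choose a $t$-extremal pair $(x_1,y_1)$, and a point $x' \in X'$ with $\pi_1(x') = x_1$. Write $\rho'$ for the function on $X'$ attached to $\pi_1^*L = \pi_2^*L$. By Lemma~\ref{finitelem}(ii) for $\pi_1$, there is a point $y'$ with $\pi_1(y') = y_1$ and $\rho'(x',y') \leq \delta t$. Put $x_2 = \pi_2(x')$ and $y_2 = \pi_2(y')$. By Lemma~\ref{finitelem}(i) for $\pi_2$, we have $\rho(x_2,y_2) \leq \delta t$. As both morphisms are finite,
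\[ \cl{x_1} = \cl{x'} = \cl{x_2}, \qquad \cl{y_1} = \cl{y'} = \cl{y_2} . \]
So $\td(y_2/x_2) = e$, and both $(x_1,y_1)$ and $(x_2,y_2)$ are $\delta t$-extremal. It follows that
\[ E_{y_1} = \cl{x_1} \cap \cl{y_1} = \cl{x_2} \cap \cl{y_2} = E_{y_2} . \]
Evaluation at the generic point $y'$ carries $\pi_i^* F \subset k(X')$ to $F_{y_i}$. Hence $\pi_1^* F$ and $\pi_2^* F$ have the same algebraic closure in $k(X')$. The subfield of $\C(X)$ generated by $\C$ and $F$ has transcendence degree $n-e$ over $\C$, and it shows that the correspondence preserves a fibration. This contradiction proves (\ref{jump}).

Now let $t > \ep(L)$. Then $d(t) \geq 1$ by Lemma~\ref{endlem}. Applying (\ref{jump}) at most $n-1$ times gives $d((2\delta)^{n-1} t) = n$, so $\tau(L) \leq (2\delta)^{n-1} t$ by the same lemma. Letting $t$ decrease to $\ep(L)$ gives the inequality. The last assertion follows from (\ref{trivial}). \qed

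\subsection{Proof of Theorem~\ref{galthm}}

In this proof $\rho$, $B$ and $d$ refer to $(X',L')$, and the action of $G$ is defined over $k$. We claim that
\begin{equation}
\label{galclaim}
0 < d(t) = d(2t) < n \quad \Longrightarrow \quad \tau(L') \leq t + \tau(L) .
\end{equation}
Assume the left side, put $e = d(t)$, and let $E_y$ and $F \subset k(X')$ be as in Proposition~\ref{plateau}. Fix a $t$-extremal pair $(x,y)$.

\vspace{0.5em}

\noindent \textbf{The Action on the Base:} Each $\gamma \in G$ preserves $L'$, hence $\rho$, and satisfies $\cl{\gamma x} = \cl{x}$ and $\cl{\gamma y} = \cl{y}$. So $(\gamma x, \gamma y)$ is $t$-extremal and $E_{\gamma y} = E_y$. For $f \in F$ we get $f(\gamma y) \in E_y$, which says that $f \circ \gamma \in F$. Thus $F$ is $G$-stable. The field generated by $\C$ and $F$ has transcendence degree $n-e < n$, so by hypothesis $G$ acts trivially on $F$.

\vspace{0.5em}

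\noindent \textbf{Invariance of the Fibre:} Let $W$ be the locus of $y$ over $E_y$, which has dimension $e$. It contains the locus of $y$ over $\cl{x} \supset E_y$, which also has dimension $e$. So the two loci agree, and $W \subset B(x,t)$.

The field $F_y = E_y \cap k(y)$ is algebraically closed in $k(y)$. In characteristic zero this implies that $k(y)$ is linearly disjoint over $F_y$ from the algebraic closure $E_y$ of $F_y$. For $\gamma \in G$, the automorphism $f(y) \mapsto f(\gamma y)$ of $k(y)$ is the identity on $F_y$. It therefore extends to an automorphism of the compositum $E_y \cdot k(y)$ which is the identity on $E_y$. So $\gamma y$ satisfies every equation over $E_y$ that $y$ does, and $\gamma y \in W$. We conclude that $\rho(x, \gamma y) \leq t$ for all $\gamma \in G$.

\vspace{0.5em}

\noindent \textbf{Taking Norms:} Let $s$ be a non-zero section of $mL'$. By Lemma~\ref{difflem}, its order at each of the $|G|$ points $\gamma y$ is at least $\ord_x s - mt$. By (\ref{normeq}),
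\[ |G| \, (\ord_x s - mt) \leq \ord_{\pi(y)} \Nm(s) \leq m |G| \, \tau(L) . \]
This proves (\ref{galclaim}).

\vspace{0.5em}

Finally let $t > \ep(L')$, so that $d(t) \geq 1$. If $d(2^{n-1} t) = n$, then $\tau(L') \leq 2^{n-1} t$ by Lemma~\ref{endlem}. Otherwise the $n$ integers $d(t) \leq d(2t) \leq \cdots \leq d(2^{n-1}t)$ lie between $1$ and $n-1$. Two consecutive ones then agree, and (\ref{galclaim}) gives $\tau(L') \leq 2^{n-2} t + \tau(L)$. Letting $t$ decrease to $\ep(L')$ proves the first inequality of the theorem. The second follows from (\ref{trivial}) and $\vol(L') = |G| \vol(L)$. \qed

\section{Applications}

\subsection{Hecke Correspondences}

Let $D$ be a bounded symmetric domain of dimension $n$, and let $A$ be the identity component of its group $\Aut(D)$ of holomorphic automorphisms. Let $\Gamma \subset \Aut(D)$ be an irreducible arithmetic lattice. We use irreducibility in the following form: whenever $A = A_1 \times A_2$ with both factors non-trivial, $\Gamma \cap A$ has dense image in $A_1$. This is automatic if $D$ is irreducible, and it holds for arithmetic subgroups of almost $\Q$-simple groups.

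Let $h \in \Aut(D)$ come from a rational point of the algebraic group defining $\Gamma$, and let $\Gamma' \subset \Gamma \cap h^{-1} \Gamma h$ have finite index in $\Gamma$. The maps $z \mapsto z$ and $z \mapsto hz$ induce finite surjective morphisms
\[ \pi_1, \pi_2 : X_{\Gamma'} \to X_{\Gamma} \]
of Baily--Borel compactifications, with $\pi_1^* L_\Gamma = L_{\Gamma'} = \pi_2^* L_\Gamma$ \cite{BB}. This is an instance of Situation~\ref{corrsit}, with $\delta = [\Gamma : \Gamma']$.

\begin{prop}
\label{heckeprop}
If no positive power of $h$ lies in $\Gamma$, then $(\pi_1,\pi_2)$ preserves no fibration. Hence
\[ \tau(L_\Gamma) \leq (2 [\Gamma : \Gamma'])^{n-1} \ep(L_\Gamma) . \]
\end{prop}

\begin{proof}
We first recall the standard argument that the closure $H$ of the group generated by $\Gamma$ and $h$ contains $A$. If $H$ were discrete, the lattice $\Gamma$ would have finite index in it, and so would contain a positive power of $h$. So the Lie algebra of $H$ is non-zero. It is normalized by $\Gamma \cap A$, hence is an ideal by the Borel density theorem. Thus $H$ contains a non-trivial direct factor of $A$, and irreducibility gives $H \supset A$.

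Suppose that $F \subset \C(X_\Gamma)$ defines a preserved fibration, and let $j$ be its transcendence degree, so $0 < j < n$. View the elements of $F$ as $\Gamma$-invariant meromorphic functions on $D$. On a dense open subset of $D$, the differentials of a transcendence basis span a holomorphic subbundle of rank $j$ of $T^*D$. Let $Z$ be the closure of the corresponding section of the Grassmann bundle. The set $Z$ depends only on the algebraic closure of $F$ in the field of meromorphic functions on $D$. It is therefore invariant under $\Gamma$ and $h$, and, being closed, under $A$.

The fibre of $Z \to D$ is a single point over a dense open set, and $A$ is transitive on $D$. So $Z$ is the graph of an $A$-invariant subbundle of $T^*D$. Under the stabilizer of a point, the cotangent spaces of the irreducible factors of $D$ are irreducible and pairwise non-isomorphic representations. Hence there is a splitting $D = D_1 \times D_2$, with $\dim D_1 = j$, for which the subbundle is $T^*D_1$. The functions in $F$ then depend only on the coordinate in $D_1$. They are invariant under the image of $\Gamma \cap A$ in the identity component of $\Aut(D_1)$. This image is dense, so the functions are constant, which contradicts $j > 0$.

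The inequality now follows from Theorem~\ref{corrthm}.
\end{proof}

\subsection{Proof of Theorem~\ref{congthm}}

Choose a non-trivial cocharacter $\mu$ of $\G$, defined over a Galois number field $K$. There are an integer $c \geq 1$ and matrices $P_i$ over $K$ such that $\mu(t) = \sum_{|i| \leq c} t^i P_i$. Call a prime $p$ \emph{good} if it splits completely in $K$ and the $P_i$ are integral at the primes above $p$.

For a good prime $p$, let $\Omega_p$ be the set of $h \in \G(\Q_p)$ such that
\begin{itemize}
\item[-] the matrices $p^c h$ and $p^c h^{-1}$ have entries in $\Z_p$; and
\item[-] some eigenvalue of $h$ is not a $p$-adic unit.
\end{itemize}
This set is open. It is non-empty, as it contains $\mu(p)$ for any embedding $K \subset \Q_p$. For $r \geq 0$, let $U_p(r)$ be the group of elements of $\G(\Q_p) \cap \GL_w(\Z_p)$ congruent to $1$ modulo $p^r$. We write $\mathbb{A}_f^p$ for the ring of finite adeles away from $p$.

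\begin{lem}
\label{goodlem}
Let $p$ be good, and let $\Gamma = \G(\Q) \cap (U_p(r) \times U^p)$ for some $r \geq 0$ and some compact open subgroup $U^p \subset \G(\mathbb{A}_f^p)$. Then
\[ \tau(L_\Gamma) \leq \big(2 p^{2cw^2}\big)^{n-1} \ep(L_\Gamma) . \]
\end{lem}

\begin{proof}
The group $\G$ is simply connected and almost $\Q$-simple, and $\G(\mathbb{R})$ is not compact. By strong approximation \cite[Thm.~7.12]{PR}, $\G(\Q)$ is dense in the group of finite adelic points of $\G$. So we can choose $h \in \G(\Q) \cap (\Omega_p \times U^p)$. Put
\[ \Gamma' = \G(\Q) \cap (U_p(r+2c) \times U^p) . \]
Then $[\Gamma : \Gamma'] \leq [U_p(r) : U_p(r+2c)] \leq p^{2cw^2}$. For $\gamma \in \Gamma'$, the matrix $h \gamma h^{-1} - 1 = h(\gamma - 1)h^{-1}$ has entries in $p^r \Z_p$. Since also $h \in U^p$, we get $h \Gamma' h^{-1} \subset \Gamma$.

The eigenvalues of elements of $\Gamma$ are $p$-adic units, so no positive power of $h$ lies in $\Gamma$. The kernel of $\G(\Q) \to \Aut(D)$ is finite and central, so the same holds for the images of $h$ and $\Gamma$ in $\Aut(D)$. Apply Proposition~\ref{heckeprop} to these images.
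\end{proof}

Fix one good prime $p$. Every $\Gamma(N)$ has the form in Lemma~\ref{goodlem}, with $r$ the exponent of $p$ in $N$. Together with (\ref{trivial}) this proves (i).

If $\Gamma(N) \subset \Gamma \subset \Gamma(1)$, then $\Gamma$ is the preimage in $\Gamma(1)$ of a subgroup of $\GL_w(\Z/N\Z)$. So it has the form in Lemma~\ref{goodlem}, with $r = 0$, for every good prime $p$ not dividing $N$. By the Chebotarev density theorem, the product of the good primes up to $T$ grows exponentially in $T$. Hence one of them does not divide $N$ and is $O(\log 2N)$. This proves (ii). \qed

\subsection{Proof of Theorem~\ref{k3thm}}

Write $\Lambda = U \oplus \Lambda_0$, and let $e, f$ be a basis of isotropic vectors for $U$. Let $h$ be the isometry of $\Lambda_{\Q}$ which sends $e$ to $2e$ and $f$ to $f/2$, and fixes $\Lambda_0$. It lies in the identity component of the real orthogonal group, so it preserves $D$. Both $2h$ and $2h^{-1}$ map each of $\Lambda$ and $\Lambda^{\vee} = U \oplus \Lambda_0^{\vee}$ into itself.

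Put $\Gamma = \widetilde{O}^{+}(\Lambda)$, so that $(\gamma - 1)\Lambda^{\vee} \subset \Lambda$ for $\gamma \in \Gamma$. Consider the subgroup
\[ \Gamma' = \{ \gamma \in \Gamma : (\gamma - 1) \Lambda^{\vee} \subset 4\Lambda \} . \]
If $\gamma_1 - 1$ and $\gamma_2 - 1$ induce the same map $\Lambda^{\vee} \to \Lambda/4\Lambda$, then $\gamma_2^{-1} \gamma_1 \in \Gamma'$. So $[\Gamma : \Gamma'] \leq 4^{(n+2)^2}$. For $\gamma \in \Gamma'$ we have
\[ (h \gamma h^{-1} - 1) \Lambda^{\vee} \subset h (\gamma - 1) \tfrac{1}{2} \Lambda^{\vee} \subset 2 h \Lambda \subset \Lambda , \]
and so $h \gamma h^{-1} \in \Gamma$. Only $\pm 1$ act trivially on $D$, and no positive power of $h$ lies in $\pm \Gamma$, since $h$ has the eigenvalue $1/2$. The domain $D$ is irreducible because $n \geq 3$, and $L_\Gamma = n\lambda$. Proposition~\ref{heckeprop} now gives
\[ \tau(\lambda) \leq \big( 2 \cdot 4^{(n+2)^2} \big)^{n-1} \ep(\lambda) , \]
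and the first assertion follows from (\ref{trivial}).

For $\mathcal{F}_g$ the lattice is $U^{2} \oplus E_8(-1)^{2} \oplus \langle 2-2g \rangle$, and $n = 19$. Gritsenko, Hulek and Sankaran \cite{GHS} compute its Hirzebruch--Mumford volume, which is proportional to $\vol(\lambda)$. For $g \geq 3$ it is an absolute constant times
\[ (g-1)^{10} \prod_{p \mid g-1} (1 + p^{-10}) . \]
Hence $\vol(\lambda) \asymp g^{10}$, which gives the second assertion. \qed

\subsection{Proof of Theorem~\ref{mgthm}}

A general curve of genus $g \geq 3$ has no automorphisms, so $\overline{M}_g[N] \to \overline{M}_g$ is Galois with group $G = \Sp_{2g}(\Z/N\Z)$. We use the following result of Farb, Kisin and Wolfson.

\begin{thm}[\cite{FKW}]
\label{fkw}
For an odd prime $p$, the cover $M_g[p] \to M_g$ has essential $p$-dimension $3g-3$. That is, after any generically finite base change of degree prime to $p$, it is not birationally the pullback of a cover of a variety of dimension less than $3g-3$.
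\end{thm}

\begin{lem}
For $N$ odd, the cover $\overline{M}_g[N] \to \overline{M}_g$ is totally incompressible.
\end{lem}

\begin{proof}
Suppose that $G$ acts non-trivially on a $G$-stable field $F$ of transcendence degree less than $3g-3$. Let $H$ be a maximal proper normal subgroup of $G$ containing the kernel of this action. By Galois theory, $G/H$ acts faithfully on $F^H$.

The group $G$ is perfect, so the simple group $G/H$ is non-abelian. The map from $G$ onto $\prod_{p \mid N} \PSp_{2g}(\mathbb{F}_p)$ has solvable kernel. Hence $H$ is the kernel of $G \to \PSp_{2g}(\mathbb{F}_p)$ for some $p$ dividing $N$. In particular $F^H$ lies in the function field of $M_g[p]$.

Let $P$ be a Sylow $p$-subgroup of $\Sp_{2g}(\mathbb{F}_p)$. As $p$ is odd, $P$ embeds in $\PSp_{2g}(\mathbb{F}_p)$, and so acts faithfully on $F^H$. The $P$-cover $M_g[p] \to M_g[p]/P$ is therefore birationally pulled back from the $P$-cover given by $F^H / (F^H)^P$, whose dimension is less than $3g-3$. Now $M_g[p]/P \to M_g$ has degree prime to $p$, and the base change of $M_g[p] \to M_g$ along it is induced from this $P$-cover. This contradicts Theorem~\ref{fkw}.
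\end{proof}

Put $n = 3g-3$. By Theorem~\ref{galthm} and (\ref{trivial}),
\[ 2^{1-n} \big( \vol(L_N)^{1/n} - \tau(L) \big) \leq \ep(L_N) \leq \tau(L_N) \leq 2^{n-1} \vol(L_N)^{1/n} + \tau(L) . \]
The number $\tau(L)$ does not depend on $N$, while
\[ \vol(L_N) = \vol(L) \, N^{g(2g+1)} \prod_{p \mid N} \prod_{i=1}^{g} (1 - p^{-2i}) \asymp N^{g(2g+1)} . \]
This proves the theorem for large $N$. The finitely many remaining values of $N$ affect only the constants, since each $L_N$ is ample. \qed

\end{document}
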